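\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\Q}{\mathcal Q}
\newcommand{\B}{\mathcal B}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\PP}{\mathbf P}
\newcommand{\ww}{\mathsf w}
\newcommand{\dl}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}
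\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Sharp unconditional deep-water limit for ILW]
{Sharp integrability conditions for the unconditional deep-water limit of the intermediate long wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine all the classes $L^\infty_tL^2_x\cap L^p_tL^q_x$ in which the intermediate long wave equation (ILW) converges unconditionally to the Benjamin-Ono equation (BO) in the deep-water limit. On both the line and the circle, convergence and uniqueness hold if and only if $q\ge3$ and $\frac1p+\frac2q\le1$. The positive part covers all $L^2$ data, and it lowers the Sobolev threshold of Forlano-Li-Zhao (2024) from $s>3-\sqrt{33/4}$ to $s\ge\frac1{10}$. The negative part shows that the limit is not unconditional in $C_tL^2$, as had been expected, nor in $C_t(L^2\cap L^q)$ for any $q<3$. It is proved by convex integration with wave packets arranged along Besicovitch sets.
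\end{abstract}

\maketitle

\section{Introduction}

This paper concerns real-valued weak solutions of the intermediate long wave equation (ILW):
\begin{equation}\label{ILW}
\dt u=\dx(\Lambda_\dl u+u^2),\qquad u|_{t=0}=u_0,
\end{equation}
on $\M=\R$ or $\T=\R/(2\pi\Z)$. Here $0<\dl<\infty$, and $\Lambda_\dl$ (often written $\mathcal G_\dl\dx$) is the Fourier multiplier with symbol $\xi\coth(\dl\xi)-\dl^{-1}$. The equation describes internal waves in a stratified fluid of depth $\dl$. As $\dl\to\infty$ the symbol tends to $|\xi|$, which leads to the Benjamin-Ono equation (BO):
\begin{equation}\label{BO}
\dt u=\dx(|D|u+u^2).
\end{equation}
We set $\Lambda_\infty=|D|$ and regard BO as the case $\dl=\infty$ of \eqref{ILW}.

Both equations generate a continuous global flow $\Phi_\dl(t)$ on $H^s(\M)$ for $s\ge0$; see \cite{IK,Mol,MP} for BO and \cite{IS,CLOP} for ILW. Chapouto-Li-Oh-Pilod \cite{CLOP} proved that $\Phi_\dl\to\Phi_\infty$ in this range, and Gassot-Laurens \cite{GL} reached $s>-\frac12$ on the circle. These results concern limits of smooth solutions. The deep-water limit is called \emph{unconditional} in a function space if it holds for all distributional solutions in that space. Forlano-Li-Zhao \cite[Theorem 1.1]{FLZ} proved that it is unconditional in $C_tH^s$ for $s>s_0=3-\sqrt{33/4}\approx0.1277$, and they expected the same down to $L^2$ \cite[Remark 1.4]{FLZ}.

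We settle the question at the $L^2$ level in all mixed Lebesgue spaces. A \emph{weak solution} on $[0,T]$ is a function $u\in L^\infty_TL^2=L^\infty([0,T];L^2(\M))$ that satisfies the equation in distributions. Since $\dt u\in L^\infty_TH^{-2}$, it has a weakly continuous representative, which we always use. For $1\le p\le\infty$ and $2\le q\le\infty$, let
\[
X^{p,q}_T=L^\infty_TL^2\cap L^p_TL^q,
\]
and consider the condition
\begin{equation}\label{cond}
q\ge3\qquad\text{and}\qquad \frac1p+\frac2q\le1.
\end{equation}

\begin{theorem}\label{THM:conv}
Let $\M=\R$ or $\T$, $1\le p\le\infty$, and $2\le q\le\infty$.

\smallskip\noindent
\textup{(i)} Suppose that \eqref{cond} holds. Let $T>0$, $s\ge0$, and $u_{0,\dl}\to u_0$ in $H^s(\M)$ as $\dl\to\infty$. Let $u_\dl$, $1\le\dl<\infty$, and $u$ be any weak solutions of \eqref{ILW} and \eqref{BO} with these data, each of which lies in $X^{p,q}_T$ or in $L^\infty_TH^{1/10}$. Then $u_\dl\to u$ in $C([0,T];H^s(\M))$. Moreover,
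\begin{equation}\label{rate}
\|u_\dl-u\|_{C_TH^{-1}}\le C\big(\|u_{0,\dl}-u_0\|_{H^{-1}}+\dl^{-1}\big),
\end{equation}
where $C$ depends only on $T$ and on a bound for the $L^2$-norms of the data.

\smallskip\noindent
\textup{(ii)} Suppose that \eqref{cond} fails, and let $u_0\in H^\infty(\M)$. Then there are $T>0$ and weak solutions $u_\dl\in C_TL^2$ of \eqref{ILW}, $1\le\dl<\infty$, with datum $u_0$ and uniformly bounded in $X^{p,q}_T$, with the following property. As $\dl\to\infty$, $u_\dl(t)\rightharpoonup\bar u(t)$ in $L^2$ for every $t\in[0,T]$, where $\bar u$ is a smooth function that does not solve \eqref{BO}.
\end{theorem}

Part (i) gives the unconditional limit in $C_tH^s$ for all $s\ge\frac1{10}$, so it contains \cite[Theorem 1.1]{FLZ}. Part (ii) with $(p,q)=(\infty,2)$ disproves the expected $L^2$ statement. In that case no subsequence of $u_\dl$ converges to any solution of BO, even in distributions.

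Behind Theorem \ref{THM:conv} is a classification of uniqueness classes. For BO, unconditional uniqueness in $H^s$ was proved by Burq-Planchon \cite{BP} ($s=\frac12$ on $\R$), Molinet-Pilod \cite{MP} ($s>\frac14$ on $\R$), Kishimoto \cite{Kis} ($s>\frac16$ on $\T$), and Mo\c{s}incat-Pilod \cite{MoP} ($s>s_0$). Molinet-Zhu \cite{MZ} have announced the range $s>\frac1{10}$ for BO on the line. For ILW, the successive results are \cite{MV,CLOP,FLZ}, ending with $s>s_0$. In the other direction, Christ \cite{Chr} and Gismondi-Ma-Pathak-Radu \cite{GMPR} constructed non-unique solutions of periodic Schr\"odinger and KdV-type equations. In those works the nonlinearity is not an integrable function and is interpreted in a generalised sense. The solutions below are ordinary distributional solutions.

\begin{theorem}\label{THM:uniq}
Let $\M=\R$ or $\T$, $0<\dl\le\infty$, $T>0$, $1\le p\le\infty$, and $2\le q\le\infty$.

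\smallskip\noindent
\textup{(i)} For every $u_0\in L^2(\M)$, \eqref{ILW} has exactly one weak solution in $L^3([0,T]\times\M)$, namely $\Phi_\dl(t)u_0$. A weak solution belongs to this class if it lies in $X^{p,q}_T$ with \eqref{cond}, or in $L^\infty_TH^{1/10}$.

\smallskip\noindent
\textup{(ii)} If \eqref{cond} fails, then for every $u_0\in H^\infty(\M)$, including $u_0=0$, \eqref{ILW} has infinitely many weak solutions in $C_TL^2\cap X^{p,q}_T$. If $q<3$, they may be taken in $C_TL^q$.
\end{theorem}

Theorem \ref{THM:conv}\,(i) follows quickly. By Theorem \ref{THM:uniq}\,(i), $u_\dl=\Phi_\dl(t)u_{0,\dl}$ and $u=\Phi_\infty(t)u_0$, so the convergence is that of \cite{CLOP}, recalled in Lemma \ref{LEM:flow}. By \eqref{Qest} below, a smooth solution of ILW solves BO up to an error of size $\dl^{-1}\|u_{0,\dl}\|_{L^2}$ in $H^{-1}$. Hence \eqref{rate} follows from the stability estimate in Proposition \ref{PROP:stab} and density. Theorem \ref{THM:conv}\,(ii) is proved together with Theorem \ref{THM:uniq}\,(ii).

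Let us describe the proof of Theorem \ref{THM:uniq}. For part (i), we first show that the flow is stable in $H^{-1}$ on bounded subsets of $L^2$. This uses Tao's gauge transform \cite{Tao} with a normal form correction built in. That combination, and the use of the linearised equation to obtain weak Lipschitz bounds, are in the spirit of Ifrim-Tataru \cite{IT}. We then truncate a weak solution in frequency and remove the resulting commutator by one normal form reduction. The remaining error is cubic. It tends to zero for $L^3$ solutions, much like the energy flux in Constantin-E-Titi \cite{CET}.

For part (ii), we use subsolutions in the sense of De~Lellis-Sz\'ekelyhidi \cite{DS}. A stress $R>0$ is replaced by the mean square of fast wave packets. Each packet has to be switched on and later off, which creates a new stress. As in Buckmaster-Vicol \cite{BV} and Cheskidov-Luo \cite{CL}, the new stress is made small by concentration. If the packets are compressed by a factor $M$ during a switching time $\tau$, it has size $\tau^{-1}M^{-1/2}$ in $L^1$, while the compression contributes $\tau M^{q/2-1}$ to $\iint|u|^q$. Both can be small precisely when $q<3$, but this requires $\tau\gg M^{-1/2}$. A single focus lasts only for a time $M^{-1}$. We sustain the compression by placing the packets along a Besicovitch set, as in Fefferman's counterexample for the ball multiplier \cite{Fef}. Our set is a random Perron tree that is compressed at both ends and spread out in between. Compare the explicit trees of Keich \cite{Kei} and Falconer's sets with prescribed projections \cite{Fal}.

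On the circle, the construction applies to every datum.

\begin{corollary}\label{COR:T}
Let $0<\dl\le\infty$, $T>0$, and $2\le q<3$. For every $u_0\in L^2(\T)$, \eqref{ILW} has infinitely many weak solutions in $C_TL^2\cap L^q([0,T]\times\T)$.
\end{corollary}

\begin{remark}\rm
The classification is complete in the Lebesgue scale. We do not determine the threshold in the Sobolev scale: the range $0<s<\frac1{10}$ is not treated, and we do not claim that $\frac1{10}$ is optimal. On the line, we prove non-uniqueness only for smooth data.
\end{remark}

Section \ref{SEC:gauge} contains the stability estimate and shows that $H^{1/10}$ solutions lie in $L^3$. Section \ref{SEC:NF} proves uniqueness, and Section \ref{SEC:CI} constructs the counterexamples. Both geometries are treated together, except in Section \ref{SEC:T}, where we prove Corollary \ref{COR:T}.

\section{Gauge transform and Strichartz estimates}\label{SEC:gauge}

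\subsection{Notation and preliminary estimates}

Fix an even $\psi\in C_c^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Let $\PP_{\le N}$ have symbol $\psi(\xi/N)$, and let $\PP_{>N}=1-\PP_{\le N}$. Set $\PP_1=\PP_{\le1}$ and $\PP_N=\PP_{\le N}-\PP_{\le N/2}$ for dyadic $N\ge2$. The projections onto $\pm\xi>0$ are $\PP_\pm$, and $f_\pm=\PP_\pm f$. A solution is called smooth if it is continuous in time with values in every $H^k$.

The operator $\Q=\Lambda_\dl-|D|+\dl^{-1}$ has symbol $2|\xi|/(e^{2\dl|\xi|}-1)\in[0,\dl^{-1}]$, and $\Q=0$ if $\dl=\infty$. In the operator norm on $L^2$, we have
\begin{equation}\label{Qest}
\|\Lambda_\dl-|D|\|\le\dl^{-1},\qquad\|\Q\|\le\dl^{-1},\qquad\|\dx\Q\|\le\dl^{-2}.
\end{equation}
The change of variables $v(t,x)=u(t,x+\dl^{-1}t)$ turns \eqref{ILW} into
\begin{equation}\label{eqv}
\LL v=\dx(v^2+\Q v),\qquad \LL:=\dt-\dx|D|.
\end{equation}
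We use the following result from \cite{MP} and \cite[Theorems 1.1 and 1.2]{CLOP}.

\begin{lemma}\label{LEM:flow}
Let $0<\dl\le\infty$, $s\ge0$, and $T>0$. Data in $H^\infty$ give global smooth solutions of \eqref{ILW}, which conserve the $L^2$-norm. The solution map extends to a continuous map $u_0\mapsto\Phi_\dl(\cdot)u_0$ from $H^s$ to $C_TH^s$. If $u_{0,\dl}\to u_0$ in $H^s$ as $\dl\to\infty$, then $\Phi_\dl(\cdot)u_{0,\dl}\to\Phi_\infty(\cdot)u_0$ in $C_TH^s$.
\end{lemma}

Let $S_T=L^\infty_TL^2\cap L^4_{T,x}$. If $T\le1$ and $(\dt+i\dx^2)w=G_1+G_2$, then
\begin{equation}\label{Str}
\|w\|_{S_T}\les\|w(0)\|_{L^2}+T^{\frac18}\|G_1\|_{L^{4/3}_{T,x}}+\|G_2\|_{L^1_TL^2}.
\end{equation}
This follows by duality and the Christ-Kiselev lemma from $\|e^{-it\dx^2}f\|_{L^4_{T,x}}\les T^{1/8}\|f\|_{L^2}$. The latter comes from the $L^8_tL^4_x$ estimate on $\R$, and from Bourgain's embedding $X^{0,3/8}\subset L^4$ on $\T$ \cite{Bou}. We also need Calder\'on's commutator estimate \cite{Cal} (see \cite[Lemma 3.2]{CLOP} for $\T$):
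\begin{equation}\label{Cal}
\|\PP_+(f\,\dx\PP_-g)\|_{L^{4/3}}\les\|\dx f\|_{L^4}\|g\|_{L^2}.
\end{equation}
Finally, for real-valued $F$ we have
\begin{equation}\label{Han}
\|(1-\PP_+)(e^{iF}g_+)\|_{L^2\cap L^4}\les(1+\|\dx F\|_{L^2})\|g\|_{H^{-1/8}}.
\end{equation}
Indeed, in the contribution of $\PP_Ng_+$ with $N\ge2$, one may replace $e^{iF}$ by $\PP_{>N/8}e^{iF}$. This function is $O(N^{-1/2}\|\dx F\|_{L^2})$ in $L^\infty$. Now use $\|\PP_Ng_+\|_{L^2\cap L^4}\les N^{1/4}\|\PP_Ng\|_{L^2}$ and sum in $N$.

\subsection{Gauge transformation and stability}

In this subsection, $C$ depends only on $L$, $T$, and $\min(\dl,1)$.

\begin{proposition}\label{PROP:stab}
Let $U\in\bigcap_kW^{1,1}([0,T];H^k)$ be real-valued and satisfy
\[
\dt U=\dx(\Lambda_\dl U+U^2)+E.
\]
If $\|U\|_{L^\infty_TL^2}\le L$ and $\|f\|_{L^2}\le L$, then
\[
\|U-\Phi_\dl(\cdot)f\|_{C_TH^{-1}}\le C\big(\|U(0)-f\|_{H^{-1}}+\|E\|_{L^1_TH^{-1}}\big).
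\]
\end{proposition}

We deduce this from a bound for the adjoint of the linearised equation.

\begin{lemma}\label{LEM:lin}
Let $u$ be a smooth solution of \eqref{ILW} with $\|u_0\|_{L^2}\le L$, and let $\phi$ be a smooth real solution of
\begin{equation}\label{adj}
\dt\phi=\Lambda_\dl\dx\phi+2u\,\dx\phi.
\end{equation}
Then $\|u\|_{L^4_{T,x}}\le C$, and $\|\phi(t)\|_{H^1}\le C\|\phi(t')\|_{H^1}$ for $t,t'\in[0,T]$.
\end{lemma}

\begin{proof}
Implicit constants may depend on $L$ and $\min(\dl,1)$. By $L^2$-conservation and the symmetry $(t,x)\mapsto(-t,-x)$, we may assume that $t'=0$ and that $T$ is small in terms of these two quantities. We pass to the frame of \eqref{eqv}. On $\T$, we also subtract the mean $\mu$ of the solution and replace $x$ by $x-2\mu t$. We translate $\phi$ in the same way. Then $v=v_++v_-$, and there is a real function $F$ on $[0,T]\times\M$ with
\begin{equation}\label{eqF}
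\dx F=v,\qquad\dt F=|D|v+v^2+\Q v.
\end{equation}
We compute
\[
(\dt+i\dx^2)e^{iF}=e^{iF}(-2\dx v_-+i\Q v),\qquad
(\dt+i\dx^2)v_+=\dx\big(v_+^2+2\PP_+(v_+v_-)+\Q v_+\big).
\]
The cross term in the product rule is $-2e^{iF}v\,\dx v_+$, and so
\begin{equation}\label{gauge}
(\dt+i\dx^2)(e^{iF}v_+)=e^{iF}\mathcal N(v),\qquad
\mathcal N(v):=-2\dx\PP_-(v_+v_-)+iv_+\Q v+\dx\Q v_+.
\end{equation}
We estimate $\PP_+(e^{iF}v_+)$ by \eqref{Str}, \eqref{Cal}, and \eqref{Qest}, and the rest of $e^{iF}v_+$ by \eqref{Han}. This gives
\[
\|v\|_{L^4_{T,x}}\le2\|e^{iF}v_+\|_{L^4_{T,x}}\les1+T^{\frac18}\|v\|_{L^4_{T,x}}^3.
\]
By continuity in $T$, we obtain $\|v\|_{S_T}\les1$ for small $T$.

Next, let $h=\dx\phi$. Then $\dt\phi=|D|h+2vh+\Q h$, so $F+\eps\phi$ satisfies \eqref{eqF}, with $v+\eps h$ in place of $v$, up to $O(\eps^2)$. Differentiating \eqref{gauge} in $\eps$, we find that $w=e^{iF}(h_++i\phi v_+)$ solves
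\[
(\dt+i\dx^2)w=i\phi e^{iF}\mathcal N(v)+e^{iF}\mathcal N'(v)h.
\]
Put $Z=\|\phi\|_{L^\infty_TH^1}+\|h\|_{L^4_{T,x}}$. Since $\|\dx(\phi e^{iF})\|_{L^4_{T,x}}\les Z$, the same three estimates give
\[
\|\PP_+w\|_{S_T}\les\|\phi(0)\|_{H^1}+T^{\frac18}Z.
\]
Now write
\[
e^{iF}h_+=\PP_+w-i\PP_+(e^{iF}\phi v_+)+(1-\PP_+)(e^{iF}h_+).
\]
By \eqref{Han} and the embedding $H^{7/8}\subset L^\infty$, we get
\[
Z\les\|\phi(0)\|_{H^1}+T^{\frac18}Z+\|\phi\|_{L^\infty_TH^{7/8}}.
\]
For any $\eps>0$, the last term is at most $\eps Z+C_\eps\|\phi\|_{L^\infty_TL^2}$. Moreover, $\frac d{dt}\|\phi\|_{L^2}^2=4\int v\phi h\,dx\les Z^2$, so $\|\phi\|_{L^\infty_TL^2}\les\|\phi(0)\|_{L^2}+T^{1/2}Z$. Choosing first $\eps$ and then $T$ small gives $Z\les\|\phi(0)\|_{H^1}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:stab}]
Let $f,g\in H^\infty$ have $L^2$-norms at most $L$, and set $u=\Phi_\dl(\cdot)(f+\theta(g-f))$ for $0\le\theta\le1$. By standard energy estimates, $u$ is differentiable in $\theta$, and \eqref{adj} can be solved with smooth data at any given time. The derivative $\dot u=\partial_\theta u$ satisfies $\dt\dot u=\dx(\Lambda_\dl\dot u+2u\dot u)$, so $\int\dot u\,\phi\,dx$ is constant in time. Lemma \ref{LEM:lin}, duality, and integration in $\theta$ give
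\begin{equation}\label{Lip}
\|\Phi_\dl(t)f-\Phi_\dl(t)g\|_{H^{-1}}\le C\|f-g\|_{H^{-1}},\qquad0\le t\le T.
\end{equation}
This extends to $L^2$ data by density.

Now let $t_j=jt/n$. By telescoping and \eqref{Lip},
\[
\|U(t)-\Phi_\dl(t)U(0)\|_{H^{-1}}\le C\sum_{j=0}^{n-1}\|U(t_{j+1})-\Phi_\dl(t/n)U(t_j)\|_{H^{-1}}.
\]
The function $U$ is bounded and uniformly continuous in every $H^k$. Hence the $j$th term is at most $\int_{t_j}^{t_{j+1}}\|E\|_{H^{-1}}dt'+o(1/n)$, uniformly in $j$. Let $n\to\infty$ and apply \eqref{Lip} once more.
\end{proof}

\subsection{Refined Strichartz estimates}

The next lemma uses frequency-dependent time intervals, following Koch-Tzvetkov \cite{KT}; see also \cite{MoP,MZ}.

\begin{lemma}\label{LEM:tenth}
Every weak solution $v\in L^\infty_TH^{1/10}$ of \eqref{eqv} belongs to $L^3_{T,x}$.
\end{lemma}

\begin{proof}
Constants may depend on $\dl$, $T$, and $\|v\|_{L^\infty_TH^{1/10}}$. Write $v_N=\PP_Nv$. For $N\ge32$, put
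\[
v^{\rm lo}=\PP_{\le N/16}v,\qquad v^{\rm hi}=v-v^{\rm lo},\qquad c_N(t)=N^{\frac1{10}}\|v^{\rm hi}(t)\|_{L^2}.
\]
Then $\sum_Nc_N(t)^2\les1$, and
\[
\LL v_N=\dx\PP_N\big((v^{\rm hi})^2+2v^{\rm lo}v^{\rm hi}\big)+\dx\Q v_N.
\]
At frequencies $|\xi|\sim N$, the kernel of the linear flow is $O(|t|^{-1/2})$ for $|t|\le N^{-1}$ in both geometries; see \cite{BGT} for $\T$. Thus the $L^4_tL^\infty_x$ Strichartz estimate, with forcing in $L^{4/3}_tL^1_x+L^1_tL^2_x$, holds on any interval $I$ with $|I|\le N^{-1}$. Starting from the time in $I$ at which $\|v_N\|_{L^2}$ is least, we obtain
\[
\|v_N\|_{L^4_IL^\infty}\les\big(|I|^{-\frac14}N^{-\frac1{10}}+|I|^{\frac12}N^{\frac45}\big)\|c_N\|_{L^4_I}
+|I|^{\frac34}N^{\frac9{10}}\|v^{\rm lo}\|_{L^4_IL^\infty}.
\]
Partition $[0,T]$ into intervals of length $\sim\eps N^{-6/5}$ and sum the fourth powers. The finite numbers $a_N=N^{-1/5}\|v_N\|_{L^4_TL^\infty}$ then satisfy
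\[
a_N\le C_\eps\|c_N\|_{L^4_T}+C\eps^{\frac34}\sum_{M\le N}(M/N)^{\frac15}a_M,\qquad N\ge32.
\]
Take the $\ell^4$-norm over $N\le N_0$, absorb the last term by choosing $\eps$ small, and let $N_0\to\infty$. This gives $(a_N)\in\ell^4$. Hence $\beta(t)=\sup_NN^{-1/5}\|v_N(t)\|_{L^\infty}$ belongs to $L^4_T$. Finally, by Schur's test,
\[
\|v\|_{L^3}^3\les\sum_{N_1\le N_2\le N_3}\|v_{N_1}\|_{L^\infty}\|v_{N_2}\|_{L^2}\|v_{N_3}\|_{L^2}
\les\beta\sum_{N_2\le N_3}N_2^{\frac15}\|v_{N_2}\|_{L^2}\|v_{N_3}\|_{L^2}\les\beta\|v\|_{H^{1/10}}^2,
\]
which is integrable in time.
\end{proof}

\section{Normal form reduction}\label{SEC:NF}

In this section, we approximate an $L^3$ solution by smooth approximate solutions.

\begin{proposition}\label{PROP:NF}
Let $u\in L^3_{T,x}$ be a weak solution of \eqref{ILW}. There are real-valued $U_N\in\bigcap_kW^{1,1}([0,T];H^k)$, bounded in $L^\infty_TL^2$, such that as $N\to\infty$, $U_N(t)\to u(t)$ in $L^2$ for every $t$, and
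\[
E_N:=\dt U_N-\dx(\Lambda_\dl U_N+U_N^2)\longrightarrow0\quad\text{in }L^1_TH^{-1}.
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{THM:uniq}\,\textup{(i)}]
By Lemma \ref{LEM:lin} and density, $\Phi_\dl(\cdot)u_0\in S_T\subset L^3_{T,x}$. Conversely, let $u\in L^3_{T,x}$ be a weak solution with datum $u_0$. Applying Proposition \ref{PROP:stab} to $U_N$ and letting $N\to\infty$ gives $u(t)=\Phi_\dl(t)u_0$.

If $q\ge3$, H\"older's inequality gives $\|u\|_{L^3}^3\le\|u\|_{L^2}^{3-r}\|u\|_{L^q}^{r}$ with $\frac1r=1-\frac2q$. Under \eqref{cond} we have $r\le p$, so $X^{p,q}_T\subset L^3_{T,x}$. The class $L^\infty_TH^{1/10}$ is covered by Lemma \ref{LEM:tenth}.
\end{proof}

\subsection{Preparations for the normal form}

Let $m(\xi)=\psi(\xi/N)$, $\xi=\xi_1+\xi_2$, and $\mu=m(\xi)-m(\xi_1)m(\xi_2)$. Thus $\mu$ is the symbol of $\PP_{\le N}(fg)-\PP_{\le N}f\cdot\PP_{\le N}g$. Let $\Pi$ be the bilinear operator with the smooth symbol
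\[
\frac\mu{\xi_1}=m(\xi)\frac{1-m(\xi_1)}{\xi_1}+m(\xi_1)\frac{m(\xi)-m(\xi_2)}{\xi_1}.
\]
Accordingly, $\Pi(f,g)=\PP_{\le N}(\mathcal Jf\cdot g)+\Pi_0(f,g)$, where $\mathcal J=i\dx^{-1}\PP_{>N}$. Define
\[
\B(f,g)=\tfrac12\sgn(D)\Pi(f,g)+\tfrac12\Pi(f,\sgn(D)g).
\]
This operator preserves real-valuedness, and its output has frequencies $O(N)$.

Let $\Omega=\xi|\xi|-\xi_1|\xi_1|-\xi_2|\xi_2|$. Checking the possible signs shows that
\[
\Omega\cdot\Big(\frac{\sgn\xi+\sgn\xi_2}{\xi_1}+\frac{\sgn\xi+\sgn\xi_1}{\xi_2}\Big)=4\xi\qquad\text{if }\xi\xi_1\xi_2\ne0.
\]
So $\Omega$ times the symmetrised symbol of $\B$ equals $\xi\mu$. This remains true when $\xi\xi_1\xi_2=0$, since both sides then vanish. For smooth $v$, it follows that
\begin{equation}\label{NFid}
\LL\B(v,v)=-\dx\big(\PP_{\le N}(v^2)-(\PP_{\le N}v)^2\big)+\B(\LL v,v)+\B(v,\LL v).
\end{equation}

\begin{lemma}\label{LEM:B}
Uniformly in $N\ge1$, we have
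\begin{gather}
\|\B(f,g)\|_{L^2}\les N^{-\frac12}\|f\|_{L^2}\|g\|_{L^2},\qquad
\|\B(f,g)\|_{L^{3/2}}\les N^{-1}\|f\|_{L^3}\|g\|_{L^3},\label{B1}\\
\|\B(\dx g,f)\|_{H^{-1}}+\|\B(f,\dx g)\|_{H^{-1}}\les\|f\|_{L^3}\|g\|_{L^{3/2}}.\label{B2}
\end{gather}
For fixed $f\in L^3$ and $g\in L^{3/2}$, the left-hand side of \eqref{B2} tends to $0$ as $N\to\infty$.
\end{lemma}

\begin{proof}
The kernel of $\mathcal J$ has $L^1$-norm $O(N^{-1})$. The symbol of $\Pi_0$ is $N^{-1}$ times a fixed $C_c^\infty$ function of $(\xi_1/N,\xi_2/N)$. Hence $\Pi$ obeys H\"older's inequality with constant $O(N^{-1})$. This gives the second bound in \eqref{B1}. The first follows by applying Bernstein's inequality from $L^1$ to $L^2$ to $\Pi$.

Next, we have
\begin{align*}
\Pi(\dx g,f)&=i\PP_{\le N}(\PP_{>N}g\cdot f)+\Pi_0(\dx g,f),\\
\Pi(f,\dx g)&=\dx\PP_{\le N}(\mathcal Jf\cdot g)-i\PP_{\le N}(\PP_{>N}f\cdot g)+\Pi_0(f,\dx g).
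\end{align*}
Every term is $O(\|f\|_{L^3}\|g\|_{L^{3/2}})$ in $L^1\subset H^{-1}$. Since $\sgn(D)$ is bounded on $H^{-1}$, $L^3$, and $L^{3/2}$, we obtain \eqref{B2}. If $f$ and $g$ have compact Fourier support, the left-hand side of \eqref{B2} vanishes for large $N$. The last claim follows by density.
\end{proof}

\subsection{The approximate solutions}

\begin{proof}[Proof of Proposition \ref{PROP:NF}]
By translation invariance, we may work with the solution $v$ of \eqref{eqv}. Apply \eqref{NFid} to $\PP_{\le M}v$, which is Lipschitz in time with values in every $H^k$. As $M\to\infty$, $\PP_{\le M}v\to v$ in $L^3_{T,x}$ and in $L^2$ at each time, and $\PP_{\le M}(v^2)\to v^2$ in $L^{3/2}_{T,x}$. By Lemma \ref{LEM:B}, the time-integrated form of \eqref{NFid} therefore holds for $v$ itself.

Set $b=\B(v,v)$ and $U_N=\PP_{\le N}v+b$. This function has bounded Fourier support and a time derivative in $L^1_TH^{-1}$, so it has the required regularity. The claims in $L^2$ follow from \eqref{B1}. By \eqref{eqv} and \eqref{NFid},
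\begin{align*}
E_N={}&\B(\dx(v^2),v)+\B(v,\dx(v^2))\\
&+\B(\dx\Q v,v)+\B(v,\dx\Q v)-\dx\Q b-\dx\big(2b\,\PP_{\le N}v+b^2\big).
\end{align*}
The first line tends to zero in $L^1_TH^{-1}$ by Lemma \ref{LEM:B} and dominated convergence, with majorant $C\|v(t)\|_{L^3}^3$. The three terms containing $\Q$ are $O(N^{-1/2})$ in $L^\infty_TL^2$. For the last term, Bernstein's inequality and \eqref{B1} give
\[
\|2b\,\PP_{\le N}v+b^2\|_{L^2}\les N^{\frac12}\big(\|b\|_{L^{3/2}}\|v\|_{L^3}+\|b\|_{L^2}^2\big)
\les N^{-\frac12}\big(\|v\|_{L^3}^3+\|v\|_{L^2}^4\big).\qedhere
\]
\end{proof}

\section{Convex integration along Besicovitch sets}\label{SEC:CI}

Throughout this section \eqref{cond} fails, so that $q<\infty$. We write $X=X^{p,q}_T$ and $\OO=(0,T)\times\M$. Let $\ww(x)=(1+x^2)^{-1}$ on $\R$ and $\ww=1$ on $\T$.

A \emph{strict subsolution} is a pair $(u,R)$ of continuous real functions on $\OO$, with $u\in C_TL^2\cap X$, $R>0$, and $\sqrt R\in X$, such that:
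\begin{itemize}
\item[(S1)] $\dt u=\dx(\Lambda_\dl u+u^2+R)$ in distributions on $\OO$;
\item[(S2)] $\inf_{I\times\M}R/\ww>0$ for every compact interval $I\subset(0,T)$;
\item[(S3)] $\inf_{\mathcal K}\|\mathbf 1_{\OO\setminus\mathcal K}\sqrt R\|_X=0$, where $\mathcal K$ ranges over the compact subsets of $\OO$.
\end{itemize}
The goal of this section is the following iteration step.

\begin{proposition}\label{PROP:step}
There is $C_1=C_1(p,q)$ with the following property. Let $0<\dl\le\infty$, let $(u,R)$ be a strict subsolution, and let $\eps>0$. Then there is a strict subsolution $(u+\dx W,R')$ with $W\in C_c^\infty(\OO)$ and
\[
\|W\|_{L^\infty}\le\eps,\qquad\|\dx W\|_X\le C_1\|\sqrt R\|_X,\qquad\|\sqrt{R'}\|_X\le\eps.
\]
\end{proposition}

We first draw the consequences.

\begin{corollary}\label{COR:h}
Let $(\bar u,R)$ be a strict subsolution and $\eps>0$. There is a weak solution $u=\bar u+\dx W\in C_TL^2\cap X$ of \eqref{ILW} which agrees with $\bar u$ at $t=0$ and $t=T$ and satisfies
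\[
\|W\|_{L^\infty}\le\eps,\qquad\|u-\bar u\|_X\le2C_1\|\sqrt R\|_X.
\]
If $p=\infty$, then $u-\bar u\in C_TL^q$.
\end{corollary}

\begin{proof}
Apply Proposition \ref{PROP:step} repeatedly, with $\eps_n=2^{-n}\min(\eps,\|\sqrt R\|_X)$ at step $n\ge1$. The series $\sum_n\dx W_n$ of test functions converges in $X$, and $R_n\to0$ in $L^\infty_TL^1$. We can therefore pass to the limit in (S1).
\end{proof}

\begin{proof}[Proof of Theorems \ref{THM:conv}\,\textup{(ii)} and \ref{THM:uniq}\,\textup{(ii)}]
Let $R=t(T-t)(1+x^2)^{-1}$ on $\R$, and $R=t(T-t)(2+\cos x)$ on $\T$. We solve (S1) with datum $u_0$ by the classical energy method, in which the skew-adjoint operator $\dx\Lambda_\dl$ plays no role. For every $T$ that is small in terms of $u_0$, this gives smooth solutions $\bar u_\dl$, $0<\dl\le\infty$, uniformly bounded in $C_TH^2$. The $L^2$ energy estimate for differences and \eqref{Qest} show that $\bar u_\dl\to\bar u_\infty$ in $C_TL^2$. Each $(\bar u_\dl,R)$ is a strict subsolution. No $\bar u_\dl$ is a solution, because $\dx R\not\equiv0$.

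Corollary \ref{COR:h} with $\eps=\dl^{-1}$ gives solutions $u_\dl$ with datum $u_0$ that are uniformly bounded in $X$. For each $t$, $u_\dl(t)-\bar u_\dl(t)\to0$ in distributions, hence weakly in $L^2$. This proves Theorem \ref{THM:conv}\,(ii) with $\bar u=\bar u_\infty$.

Now fix $\dl$ and let $\eps\to0$. The resulting solutions converge in distributions to $\bar u_\dl$, which is not a solution. Hence infinitely many of them are distinct. They all equal $\bar u_\dl(T)\in H^\infty$ at time $T$, so the smooth flow extends them to any longer interval. For $q<3$, taking $p=\infty$ gives solutions in $C_TL^q$.
\end{proof}

\subsection{A random Perron tree}

A family of lines through one point is compressed by the factor $1/d$ at distance $d$ from that point. The next lemma gives a single family that behaves in this way near each of finitely many prescribed positions.

\begin{lemma}\label{LEM:tree}
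Let $\Gamma=\{z_1<\dots<z_n\}\subset[0,1]$ and $d(z)=\dist(z,\Gamma)$. Let $k\ge2$ be an integer, $0\le\gamma<1$, and $\beta>0$. There are finitely many real $g_\nu\in C_c^\infty(\R)$ and $\eta_\nu\in\R$ such that $\rho(z,y)=\sum_\nu g_\nu(y-\eta_\nu z)^2$ satisfies, for $0\le z\le1$,
\begin{equation}\label{tree1}
\int\rho\,dy=1,\qquad\supp\rho(z,\cdot)\subset[-2,2],\qquad|\supp\rho(z,\cdot)|\le d(z)+\beta.
\end{equation}
Moreover, with $C_k$ depending only on $k$,
\begin{equation}\label{tree2}
\int_0^1h(z)^\gamma dz\le C_k\int_0^1d(z)^{-\gamma}dz,\qquad\text{where }h(z):=\Big(\int\rho^k\,dy\Big)^{\frac1{k-1}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b\ge2$ be a large integer, and consider words of length at most $n$ in the letters $0,\dots,b-1$. Attach to the words independent random variables $\omega_\mu$, uniform on $[0,1)$. Define affine functions by $Y_\emptyset=0$ and, for a word $\nu=(\mu,i)$ of length $j$,
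\[
Y_\nu(z)=Y_\mu(z)+b^{-j}(i+\omega_\mu)(z-z_j).
\]
Fix a real $g\in C_c^\infty((0,1))$ with $\int g^2=1$, and set
\[
\rho(z,y)=\sum_{|\nu|=n}g\big(b^n(y-Y_\nu(z))\big)^2.
\]
This has the required form, and $\int\rho\,dy=1$.

\smallskip\noindent
\emph{The support.} Fix $z$, and write $d_j=|z-z_j|$ and $d_{n+1}=1$. Define intervals by
\[
I_n=[0,b^{-n}],\qquad I_{j-1}=I_j+b^{1-j}(z-z_j)[0,1].
\]
If $\nu=(\mu,i)$ has length $j$, then $Y_\nu(z)+I_j\subset Y_\mu(z)+I_{j-1}$. Write $|I_j|=b^{-j}e_j$. Then $e_n=1$ and $e_{j-1}=d_j+e_j/b$, so that
\[
e_j\le2,\qquad d_j\le e_{j-1}\le d_j+2/b.
\]
Let $Z_j(y)$ be the number of words $\nu$ of length $j$ with $y\in Y_\nu(z)+I_j$. Then $\int Z_j\,dy=e_j$ and $\rho\le\|g\|_{L^\infty}^2Z_n$. By nesting, $\supp\rho(z,\cdot)\subset\{Z_j\ge1\}$ for every $j$. Since $0\in I_0$, this proves \eqref{tree1} when $2/b\le\beta$.

\smallskip\noindent
\emph{The moments.} Let $z\in(0,1)\setminus\Gamma$ and fix $y$. A word $(\mu,i)$ is counted in $Z_j$ only if $\mu$ is counted in $Z_{j-1}$ and $i+\omega_\mu$ lies in an interval of length $r_j=e_j/d_j$ determined by $Y_\mu(z)$. Let $\zeta_\mu$ be the number of points of $\omega_\mu+\Z$ in that interval. Then $Z_j\le\sum\zeta_\mu$, where the sum runs over the words counted in $Z_{j-1}$. Conditionally on the variables attached to shorter words, these $\zeta_\mu$ are independent, take values in $\{\lfloor r_j\rfloor,\lfloor r_j\rfloor+1\}$, and have mean $r_j$.

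Write $[x]_k=x(x+1)\cdots(x+k-1)$. If $r\ge1$, $l=\lfloor r\rfloor$, and $\zeta\in\{l,l+1\}$ has mean $r$, then for every integer $i\ge0$,
\[
\E[\zeta]_i=[l]_i\Big(1+\frac{i(r-l)}l\Big)\le[l]_i\Big(\frac rl\Big)^i\le r^i[1]_i.
\]
Together with the identity $[x+x']_k=\sum_i\binom ki[x]_i[x']_{k-i}$, this gives
\begin{equation}\label{birth}
\E[Z_j]_k\le r_j^k\,\E[Z_{j-1}]_k\qquad\text{if }r_j\ge1.
\end{equation}

For all but finitely many $z$, the nearest point $z_m\in\Gamma$ is unique, and then
\[
d_1>\dots>d_m=d(z)<d_{m+1}<\dots<d_{n+1}.
\]
As $b\to\infty$, we have $r_j\to d_{j+1}/d_j$. So for large $b$, depending on $z$, we have $r_j<1$ for $j<m$ and $r_j>1$ for $j\ge m$. The first fact gives $Z_{m-1}\le1$, and hence $[Z_{m-1}]_k=k!\,Z_{m-1}$. Then \eqref{birth} gives
\[
\E\int Z_n^k\,dy\le k!\,(r_m\cdots r_n)^ke_{m-1}\longrightarrow k!\,d(z)^{1-k}.
\]
By Jensen's inequality, $\limsup_{b\to\infty}\E\,h(z)^\gamma\les_kd(z)^{-\gamma}$.

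We also have the deterministic bound $Z_n\le\prod_j(1+2/d_j)\le C(\Gamma)/d(z)$. It gives $h(z)\le\sup_y\rho\les C(\Gamma)/d(z)$, uniformly in $b$. Since $d^{-\gamma}$ is integrable, the reverse Fatou lemma yields
\[
\limsup_{b\to\infty}\E\int_0^1h^\gamma dz\les_k\int_0^1d^{-\gamma}dz.
\]
Thus \eqref{tree2} holds for all large $b$ and some choice of the $\omega_\mu$.
\end{proof}

\subsection{The building blocks}

There are two cases, which we label by $\iota\in\{0,1\}$.
\begin{itemize}
\item If $\frac1p+\frac2q>1$, we set $\iota=0$ and $\bar p=p$.
\item Otherwise $q<3$, and we set $\iota=1$ and $\bar p=q$.
\end{itemize}
In both cases $\bar p<\infty$ and
\begin{equation}\label{gamma}
\gamma:=\bar p\,\Big(\frac12-\frac1q\Big)<\frac12.
\end{equation}
From now on, angular variables carry normalised measure, and $\av{\cdot}$ denotes the mean over all of them. Let $\mathcal Y=L^\infty_zL^2_y\cap L^{\bar p}_zL^q_y$ on $\T^2$.

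\begin{lemma}\label{LEM:block}
For every $\eps'>0$, there are finitely many real $A_\nu\in C^\infty(\T^2)$, supported in $\{0<z<1\}$, and rationally independent $\eta_\nu\in\R$ with the following property. Set $B_\nu=(\partial_z+\eta_\nu\partial_y)A_\nu$, $|A|^2=\sum A_\nu^2$, and $|B|^2=\sum B_\nu^2$. Then
\[
\av{|A|^2}=1,\qquad\big\||A|\big\|_{\mathcal Y}\le C(p,q),\qquad\big\||B|^{\frac12}\big\|_{\mathcal Y}\le\eps'.
\]
\end{lemma}

\begin{proof}
By \eqref{gamma}, we can fix $\alpha$ with $\gamma<\alpha<\frac12$. For a large integer $M$, let
\[
\tau=M^{-\alpha},\qquad J=[0,\tau]\cup[1-\tau,1],\qquad\Gamma=J\cap M^{-1}\Z.
\]
Then $d\le M^{-1}$ on $J$, and $\int_0^1d^{-\gamma}dz\les1+\tau M^\gamma\les1$. Apply Lemma \ref{LEM:tree} with $\beta=M^{-1}$ and $k=\lceil q\rceil$.

Take $\chi\in C_c^\infty((0,1))$ with $0\le\chi\le1$, $\chi=1$ on $[\tau,1-\tau]$, and $|\chi'|\les\tau^{-1}$. On $[-\pi,\pi]^2$, define
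\[
A_\nu=c_0\chi(z)g_\nu(y-\eta_\nu z),
\]
where $c_0\sim1$ is chosen so that $\av{|A|^2}=1$. With $f=\rho(z,\cdot)^{1/2}$, we have $|A|=c_0\chi f$ and $|B|=c_0|\chi'|f$.

Let $r\in\{2,q\}$. Jensen's inequality for the probability measure $\rho\,dy$ gives $\|f\|_{L^r(\R)}\le h(z)^{1/2-1/r}$. So \eqref{tree2} bounds $\mathbf 1_{[0,1]}(z)f$, and hence $|A|$, in $\mathcal Y$ uniformly in $M$.

Next, let $\sigma=|\supp f|$. H\"older's inequality on $\R$ gives $\|f\|_{L^{r/2}}\le\sigma^{1/r}\|f\|_{L^r}$ and $1=\|f\|_{L^2}\le\sigma^{1/2-1/r}\|f\|_{L^r}$. Multiplying these, we get $\|f\|_{L^{r/2}}\le\sigma^{1/2}\|f\|_{L^r}^2$. On the support of $\chi'$ we have $\sigma\le2/M$, and therefore
\[
\big\||B|^{\frac12}\big\|_{L^r_y}^2\les M^{\alpha-\frac12}\|f\|_{L^r}^2.
\]
For large $M$, this gives $\||B|^{1/2}\|_{\mathcal Y}\le\eps'/2$. Finally, keeping the $A_\nu$ fixed, we perturb the $\eta_\nu$ to make them rationally independent. This changes $B$ by an arbitrarily small amount in $L^\infty$.
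\end{proof}

\subsection{The iteration step}

Let $\varphi(\xi)$ be $\xi$ times the symbol of $\Lambda_\dl$. If $g$ is smooth and supported in a fixed compact subset of $\M$, then, uniformly in $\xi\in\Z$,
\begin{equation}\label{WKB}
\big|\Lambda_\dl\dx(ge^{i\xi x})-\big(i\varphi(\xi)g+2|\xi|\dx g\big)e^{i\xi x}\big|\les\|g\|_{H^3}\,\ww(x).
\end{equation}
Indeed, $\varphi'$ is Lipschitz and $\varphi'(\xi)=2|\xi|+O(1)$. The remainder $r(\zeta)=\varphi(\xi+\zeta)-\varphi(\xi)-\varphi'(\xi)\zeta$ and its first two derivatives are $O(1+\zeta^2)$. Hence $r\widehat g$ is $O(\|g\|_{H^3})$ in $W^{2,1}(\R)$, or in $\ell^1(\Z)$ on the circle. Fourier inversion gives \eqref{WKB}.

\begin{proof}[Proof of Proposition \ref{PROP:step}]
As $\eps$ is arbitrary, it suffices to obtain $\|\sqrt{R'}\|_X\le C(p,q)\eps$ in place of the last bound.

\smallskip\noindent
\textbf{Step 1: the amplitude.}
By (S3) and the continuity of $R>0$, there is $0\le a\in C_c^\infty(\OO)$ with $2a^2<R$ and $\|(R-2a^2)^{1/2}\|_X\le\eps$. Let $a^*(t,x)$ and $a_*(t,x)$ be the maximum and the minimum of $a(t,x')$ over $|x'-x|\le8/K$. We fix an integer $K$ so large that
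\[
2(a^*)^2<R,\qquad\|(R-2a_*^2)^{\frac12}\|_X\le2\eps.
\]
Let $I\subset(0,T)$ be a compact interval containing the time support of $a$. By (S2), there is $c_1>0$ such that
\begin{equation}\label{room}
R-2(a^*)^2\ge3c_1\ww\quad\text{on }I\times\M,\qquad\|(c_1\ww)^{\frac12}\|_X\le\eps.
\end{equation}

\smallskip\noindent
\textbf{Step 2: the profiles.}
Apply Lemma \ref{LEM:block} with $\eps'$ so small that
\begin{equation}\label{epsp}
4Ka^*(\eps')^2\le c_1\ww,\qquad K^{\frac12}\|(a^*)^{\frac12}\|_X\,\eps'\le\eps.
\end{equation}
Then choose a smooth real function $\tilde u$ on $\OO$, uniformly close to $u$ on $\supp a^*$, so that
\begin{equation}\label{ut}
4|u-\tilde u|\,a^*\sum_\nu\|A_\nu\|_{L^\infty}\le\tfrac13c_1\ww.
\end{equation}
For $0\le z\le1$, define
\[
c(t,x,z)=a\Big(t,x+\frac zK\Big)\exp\Big(i\int_x^{x+z/K}\tilde u(t,x')\,dx'\Big).
\]
Then $a_*\le|c|\le a^*$ and
\begin{equation}\label{transp}
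(K\partial_z-\dx)c=i\tilde uc.
\end{equation}
Introduce one angle $\theta_\nu\in\T$ for each $\nu$, and set
\[
U=c\sum_\nu A_\nu(z,y)e^{i\theta_\nu},\qquad V=c\sum_\nu B_\nu(z,y)e^{i\theta_\nu},\qquad H=4(\re U)^2+4K|V|.
\]
These are functions of $(t,x)$ and of the angles $(z,y,\theta)$. We have $\av{4(\re U)^2}=2\av{|c|^2|A|^2}$ and $\av{|V|}\le a^*\av{|B|}\le a^*(\eps')^2$. By \eqref{epsp},
\begin{equation}\label{meanH}
2a_*^2\le\av H\le2(a^*)^2+c_1\ww.
\end{equation}

The function $H$ is continuous, and it is unchanged when $\pi$ is added to every $\theta_\nu$. Its Fourier coefficients in the angles belong to $C_c^\infty(\OO)$, because $|c|=a(t,x+z/K)$ is smooth. A Fej\'er mean of $H-\av H$ therefore gives a real finite sum
\[
G=\sum_{\mathbf n}G_{\mathbf n}(t,x)e^{i(jz+ly+\mathbf k\cdot\theta)},\qquad\mathbf n=(j,l,\mathbf k)\ne0,\quad\textstyle\sum_\nu k_\nu\text{ even},
\]
with smooth coefficients supported in $\supp a^*$, such that
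\begin{equation}\label{Fejer}
|H-\av H-G|\le\tfrac13c_1\ww.
\end{equation}

\smallskip\noindent
\textbf{Step 3: the phases.}
Everything chosen so far is now fixed, and constants in Steps 3 and 4 may depend on it. For a large integer $\kappa$, put $N=\kappa^4$ and $N_\nu=N-\lfloor K\eta_\nu\kappa^3\rfloor$. Given a profile $P(t,x,z,y,\theta)$, let $P^\sharp(t,x)$ be its value at
\begin{equation}\label{phases}
z=K\big(\iota x+2(1+\iota)Nt\big),\qquad y=\kappa(x+2Nt),\qquad\theta_\nu=N_\nu x+\varphi(N_\nu)t\pmod{2\pi}.
\end{equation}
The phase $jz+ly+\mathbf k\cdot\theta$ becomes $\xi_{\mathbf n}x+\omega_{\mathbf n}t$, with $\xi_{\mathbf n}\in\Z$. Put $\Omega_{\mathbf n}=\omega_{\mathbf n}-\varphi(\xi_{\mathbf n})$ and $\varsigma=\sum_\nu k_\nu$. Note that $\varphi(N_\nu)=N^2+2N(N_\nu-N)+O(\kappa^6)$. For fixed $\mathbf n\neq0$ and $\kappa\to\infty$, we find the following, up to factors $1+o(1)$:
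\[
\begin{array}{l|l|l}
\text{case}&\xi_{\mathbf n}&\Omega_{\mathbf n}\\\hline
|\varsigma|\ge2&\varsigma N&\varsigma(1-|\varsigma|)N^2\\
\varsigma=0,\ \mathbf k\ne0&-K(\mathbf k\cdot\eta)\kappa^3&2N\xi_{\mathbf n}\\
\mathbf k=0,\ l\ne0&l\kappa&2N\xi_{\mathbf n}\\
\mathbf k=0,\ l=0&\iota jK&2(1+\iota)jKN
\end{array}
\]
In the second case, $\mathbf k\cdot\eta\ne0$ by rational independence. Consequently, for large $\kappa$,
\begin{equation}\label{nonres}
|\Omega_{\mathbf n}|\gtrsim N(1+|\xi_{\mathbf n}|)\qquad\text{for every }\mathbf n\text{ occurring in }G.
\end{equation}
Since $|\xi_{\mathbf n}|\sim N$ also when $|\varsigma|=1$, we have in addition
\begin{equation}\label{equi}
|\xi_{\mathbf n}|\to\infty\qquad\text{whenever }(l,\mathbf k)\ne0.
\end{equation}

\smallskip\noindent
\textbf{Step 4: the new subsolution.}
Define the real function
\[
W=\frac2N\im U^\sharp+\sum_{\mathbf n}\frac{G_{\mathbf n}}{i\Omega_{\mathbf n}}e^{i(\xi_{\mathbf n}x+\omega_{\mathbf n}t)}\in C_c^\infty(\OO).
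\]
By \eqref{nonres}, $\|W\|_{L^\infty}=O(N^{-1})$ and
\begin{equation}\label{Wx}
\dx W=2\re U^\sharp+O(\kappa^{-1}\ww).
\end{equation}
By the chain rule, \eqref{phases}, and \eqref{transp},
\begin{align*}
\frac1{2N}(\dt-2N_\nu\dx)(cA_\nu)^\sharp
&=\big((K\partial_z+K\eta_\nu\partial_y-\dx)(cA_\nu)\big)^\sharp+O(\kappa^{-1}\ww)\\
&=\big(i\tilde ucA_\nu+KcB_\nu\big)^\sharp+O(\kappa^{-1}\ww).
\end{align*}
We now apply \eqref{WKB} to each term of $W$. For the first part of $W$, we use $\|(cA_\nu)^\sharp(t)\|_{H^3}=O(\kappa^3)=O(N/\kappa)$. For the second part, we use \eqref{nonres}. The result is
\begin{equation}\label{LW}
\dt W-\Lambda_\dl\dx W=\big(4\tilde u\re U+4K\im V+G\big)^\sharp+O(\kappa^{-1}\ww).
\end{equation}

The pair $(u+\dx W,R')$ satisfies (S1) with the continuous function
\[
R'=R+\dt W-\Lambda_\dl\dx W-2u\,\dx W-(\dx W)^2.
\]
For $t\notin I$ we have $R'=R$. For $t\in I$ and large $\kappa$, \eqref{Wx}, \eqref{LW}, \eqref{ut}, and \eqref{Fejer} give
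\[
R'=R-\av H+4K\big(|V|+\im V\big)^\sharp+e,\qquad|e|\le c_1\ww.
\]
By \eqref{room} and \eqref{meanH}, it follows that
\begin{equation}\label{Rp}
c_1\ww\le R'\le(R-2a_*^2)+8K|V^\sharp|+c_1\ww\qquad\text{on }I\times\M.
\end{equation}
This proves (S2). It also gives $R'\le R+C\mathbf 1_I\ww$, which implies (S3) because $q<\infty$.

\smallskip\noindent
\textbf{Step 5: the norms.}
We claim that, with constants depending only on $p$ and $q$,
\begin{equation}\label{norms}
\limsup_{\kappa\to\infty}\|U^\sharp\|_X\les\|a^*\|_X\big\||A|\big\|_{\mathcal Y},\qquad
\limsup_{\kappa\to\infty}\big\||V^\sharp|^{\frac12}\big\|_X\les\|(a^*)^{\frac12}\|_X\big\||B|^{\frac12}\big\|_{\mathcal Y}.
\end{equation}
Let $(P,\lambda,\mathsf b)$ be either $(|U|,1,|A|)$ or $(|V|^{1/2},\frac12,|B|^{1/2})$, and let $r\in\{2,q\}$. Approximate $P^r$ uniformly by trigonometric polynomials in the angles, with smooth coefficients supported in a fixed compact set. By \eqref{equi}, we may then replace $P^r$ by its mean in $(y,\theta)$ in the integral $\int(P^r)^\sharp dx$, with an error that is $o(1)$ uniformly in $t$. Khintchine's inequality in $\theta$, whose constant does not depend on the number of terms, gives
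\begin{equation}\label{slice}
\|P^\sharp(t)\|_{L^r}^r\le C_r\int_\M a\Big(t,x+\frac zK\Big)^{\lambda r}\|\mathsf b(z,\cdot)\|_{L^r_y}^r\,dx+o(1).
\end{equation}
Here $z=z(t,x)\in[0,2\pi)$ is given by \eqref{phases}, and the integrand vanishes unless $z<1$.

Suppose that $\iota=0$. Then $z$ does not depend on $x$, and the integral in \eqref{slice} equals $\|a(t)^\lambda\|_{L^r}^r\|\mathsf b(2KNt,\cdot)\|_{L^r_y}^r$. For $r=2$, we take the supremum in $t$. For $r=q$, we use
\[
\int_0^T\|a(t)^\lambda\|_{L^q}^p\|\mathsf b(2KNt,\cdot)\|_{L^q_y}^p\,dt\longrightarrow\|a^\lambda\|_{L^p_TL^q}^p\|\mathsf b\|_{L^p_zL^q_y}^p.
\]

Suppose that $\iota=1$. Divide $\M$ into intervals of length $2\pi/K$. On each of them, $z$ runs once around the circle. Moreover, for $z<1$, $a(t,x+z/K)$ is at most the minimum of $a^*(t,\cdot)$ over the interval, since $2\pi+1<8$. So for every $t$, the integral in \eqref{slice} is at most $\|a^*(t)^\lambda\|_{L^r}^r\|\mathsf b\|_{L^r(\T^2)}^r$. As $\bar p=q$, we have $\|\mathsf b\|_{L^r(\T^2)}\le\|\mathsf b\|_{\mathcal Y}$. This proves \eqref{norms} in both cases.

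Since $a^*\le\sqrt R$, Lemma \ref{LEM:block}, \eqref{Wx}, and \eqref{norms} give $\|\dx W\|_X\le C_1\|\sqrt R\|_X$ for large $\kappa$. Finally, \eqref{Rp}, \eqref{room}, \eqref{norms}, and \eqref{epsp} give
\[
\|\sqrt{R'}\|_X\le3\eps+(8K)^{\frac12}\big\||V^\sharp|^{\frac12}\big\|_X\le C(p,q)\eps.\qedhere
\]
\end{proof}

\section{On rough data in the periodic setting}\label{SEC:T}

On the circle, constants are integrable. This allows us to build a strict subsolution from any $L^2$ solution by averaging its translates.

\begin{proof}[Proof of Corollary \ref{COR:T}]
We take $X=X^{q,q}_T$. By Theorem \ref{THM:uniq}\,(ii), we may assume that $u_0$ is not constant. Let $u=\Phi_\dl(\cdot)u_0$, which lies in $C_TL^2\cap X$. Let $\sigma$ be a standard Gaussian random variable, and let $\ell(t)=\lambda t^2(T-t)^2$ with $\lambda>0$. Define
\[
u^\sigma(t,x)=u(t,x+\ell(t)\sigma),\qquad\bar u=\E\,u^\sigma,\qquad
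R=\E\big(u^\sigma-\bar u+\tfrac12\ell'\sigma\big)^2+\ell.
\]
We have
\[
\dt\bar u=\dx\big(\Lambda_\dl\bar u+\E(u^\sigma)^2+\ell'\,\E(\sigma u^\sigma)\big),\qquad
\bar u^2+R=\E(u^\sigma)^2+\ell'\,\E(\sigma u^\sigma)+\tfrac14(\ell')^2+\ell.
\]
The last two terms do not depend on $x$, so (S1) holds. For $0<t<T$, the expectations here are convolutions of $u,u^2\in C_TL^1$ with smooth kernels. Hence $\bar u$ and $R$ are continuous on $\OO$. Also $\bar u\in C_TL^2\cap X$ and $\bar u(0)=u_0$, and (S2) holds because $R\ge\ell$.

For $r\in\{2,q\}$, Minkowski's inequality gives
\[
\|\sqrt{R(t)}\|_{L^r}\les\big(\E\|u^\sigma(t)-u(t)\|_{L^r}^2\big)^{\frac12}+|\ell'(t)|+\ell(t)^{\frac12}.
\]
For $r=2$, the right-hand side is bounded, and it tends to zero as $t\to0$ or $t\to T$ because $u([0,T])$ is compact in $L^2$. For $r=q$, it is $O(1+\|u(t)\|_{L^q})$, which belongs to $L^q_T$. Thus $\sqrt R\in X$ and (S3) holds.

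By Corollary \ref{COR:h}, $\bar u$ is a distributional limit of weak solutions in $C_TL^2\cap X$ with datum $u_0$. Its Fourier coefficients are $e^{-\ell(t)^2n^2/2}\,\widehat u(t,n)$, so different values of $\lambda$ give different functions $\bar u$. The set of such solutions therefore has infinite closure, and so it is infinite.
\end{proof}

\end{document}
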